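\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,centering,textwidth=6in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CO}{\mathcal{O}}
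\newcommand{\tors}{\mathrm{tors}}

\title[Torsion groups of automorphisms]{Torsion subgroups of automorphism groups of open algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the torsion groups that act faithfully on algebraic varieties over an algebraically closed field of characteristic zero. They are exactly those that have a nilpotent subgroup of class at most two and of finite index, and whose finite abelian subgroups have boundedly many generators. Each such group acts freely on a smooth affine variety, which depends only on the index and on the bound for the number of generators. In particular, the direct sum over all primes $p$ of the Heisenberg groups of order $p^3$ acts freely on a smooth affine variety. Thus neither Jordan's theorem nor Schur's theorem on torsion linear groups extends to automorphism groups of affine varieties.
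\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We fix an algebraically closed field $k$ of characteristic zero. A variety is an integral separated $k$-scheme of finite type. The groups of biregular and of birational automorphisms of a variety $X$ are denoted by $\Aut(X)$ and $\Bir(X)$. An action of an abstract group on $X$ is a homomorphism to $\Aut(X)$. It is {\sl free} if only the identity element has fixed points.

We begin with a notion due to Popov \cite{Po1}.

\begin{defn}
A group is {\bf Jordan} if its finite subgroups have normal abelian subgroups of uniformly bounded index.
\end{defn}

\begin{defn}
Let $\Gamma$ be a group.
\begin{itemize}
\item[(a)] $\Gamma$ is a {\sl torsion} group if all its elements have finite order. It is {\sl locally finite} if all its finitely generated subgroups are finite.
\item[(b)] We write $a(\Gamma)\le a$ if $a$ generators suffice for every finite abelian subgroup of $\Gamma$. If this holds for some $a$, then $\Gamma$ is {\sl quasi-bounded} \cite{BZ2}.
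\item[(c)] $\Gamma$ is a {\sl two-step} group if it is nilpotent of class at most two, that is, if its commutator subgroup is central.
\end{itemize}
\end{defn}

Jordan proved that $\GL_n(k)$ is a Jordan group. Schur extended this to infinite groups: every torsion subgroup of $\GL_n(k)$ has an abelian subgroup of finite index. Popov asked whether $\Aut(X)$ is Jordan for every variety $X$, and in particular for every affine one \cite{Po1,Po2}. The counterpart of Schur's theorem has been studied, in a uniform version, under the name of the T-Jordan property \cite{MPZ}. See \cite{LMZ} for a recent survey.

Both theorems hold for $\Aut(X)$ when $\dim X\le 2$ \cite{Po1,BZ1}, when $X$ is projective \cite{MZ}, and when $X$ is not uniruled or has irregularity zero \cite{PS,Bi}. (For automorphism groups of varieties the second property follows from the first, by the argument in the proof of Theorem \ref{class}.) In contrast, Zarhin showed by means of theta groups that $\Bir(A\times\BP^1)$ is not Jordan for a nonzero abelian variety $A$ \cite{Za}. Bandman and Zarhin proved that $\Aut(W)$ is nevertheless Jordan for every quasiprojective $W$ birational to $A\times\BP^1$, and more generally when $A$ is any smooth projective variety without rational curves \cite{BZ2}.

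For birational groups the correct substitute for Jordan's theorem is known. Guld proved that finite subgroups of $\Bir(X)$ have two-step subgroups of bounded index \cite{Gu}. D.~Szab\'o showed that all finite two-step groups of a given rank act birationally on a single variety \cite{Sz}. The theorems of \cite{MZ} and \cite{BZ2} suggest that biregular actions obey further restrictions. Our main result shows that, when all varieties are allowed, there are none, even for infinite torsion groups.

\begin{theorem}\label{main}
For every $a\ge1$ there is a smooth affine variety $W_a$, birational to the product of an abelian variety and a projective space, such that every two-step torsion group $\Gamma$ with $a(\Gamma)\le a$ acts freely on $W_a$.
\end{theorem}

Together with the known restrictions, this determines the torsion groups of automorphisms of algebraic varieties.

\begin{theorem}\label{class}
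For a torsion group $\Gamma$ the following conditions are equivalent.
\begin{itemize}
\item[(i)] $\Gamma$ acts freely on a smooth affine variety.
\item[(ii)] $\Gamma$ embeds in $\Aut(X)$ for some variety $X$.
\item[(iii)] $\Gamma$ is locally finite and embeds in $\Bir(X)$ for some variety $X$.
\item[(iv)] $\Gamma$ is quasi-bounded and has a two-step subgroup of finite index.
\end{itemize}
\end{theorem}

\begin{corollary}\label{bir}
For every variety $X$ there is a smooth affine variety $W$ on which every locally finite subgroup of $\Bir(X)$ acts freely.
\end{corollary}

\begin{corollary}\label{heis}
Let $\mathcal H_p$ be the group of upper unitriangular $3\times3$ matrices over $\BF_p$. The group $\bigoplus_p\mathcal H_p$, where $p$ runs over all primes, acts freely on a smooth affine variety $W$. Hence $\Aut(W)$ contains a torsion subgroup with no abelian subgroup of finite index, and it is not Jordan.
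\end{corollary}

The main difficulty is to make infinitely many Sylow subgroups act {\sl simultaneously}. This is strictly more than the failure of the Jordan property, as the next statement shows.

\begin{proposition}\label{bundles}
Let $k=\BC$, and let $W$ be a Zariski locally trivial $\BA^n$-bundle over an abelian variety. Then every torsion subgroup of $\Aut(W)$ has an abelian subgroup of finite index. However, $\Aut(W)$ need not be Jordan.
\end{proposition}

\begin{remark}
To prove Theorem \ref{main}, we let each finite subgroup act on the frame bundle of an equivariant vector bundle that is trivial when the action is forgotten. Theta groups are used as in \cite{Za}. The idea of trivializing the underlying bundle comes from the smooth examples of Csik\'os, Pyber and E.~Szab\'o \cite{CPS}. The reduction to cyclic centers and the use of Waring's problem follow \cite{Sz}. We also use Jouanolou's affine torsors \cite{Jo} and Danielewski's fiber product argument \cite{Da}.

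The central new step is Proposition \ref{finite}. It says that, after multiplication by one copy of the general linear group, these actions of a fixed finite group fall into finitely many isomorphism classes. We make no attempt to minimize the dimension of $W_a$.
\end{remark}

Section \ref{s1} collects notation and auxiliary results on vector bundles and matrices over affine varieties. In Section \ref{s2} we construct the equivariant bundles and prove the finiteness statement. The results stated above are proved in Section \ref{s3}.

\section{Preliminaries}\label{s1}

We use the following notation and standard facts.

\begin{itemize}
\item $E$ is a fixed elliptic curve with origin $o$. For an abelian variety $A$, we write $[m]$ for multiplication by $m$, $A[m]$ for its kernel, and $A_{\tors}$ for the group of torsion points.

\item If a finite group $G$ acts on a variety $U$, a {\sl $G$-bundle} is a $G$-equivariant vector bundle, and $K_0^G(U)$ is the Grothendieck group of $G$-bundles. If $U$ is affine and the action is free, $G$-bundles on $U$ are the same as vector bundles on $U/G$.

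\item Let $U$ be a smooth affine variety of dimension $d$. A vector bundle of rank $>d$ on $U$ has any given line bundle as a direct summand, and every element of $K_0(U)$ of rank $>d$ is the class of a vector bundle ({\sl Serre's theorem}). Bundles of rank $>d$ with the same class are isomorphic ({\sl Bass's theorem}). Every $\nu\in K_0(U)$ of rank zero satisfies $\nu^{d+1}=0$. See \cite[Chapters IV and IX]{Ba}.

\item If $U$ is smooth and affine, every vector bundle on $U\times\BA^1$ is pulled back from $U$ ({\sl Lindel's theorem} \cite{Li}).

\item For a commutative ring $R$, a matrix $\gamma\in\SL_r(R)$ is {\sl null-homotopic} if there is $\alpha\in\SL_r(R[z])$ with $\alpha(0)=1$ and $\alpha(1)=\gamma$. Such matrices form a normal subgroup, which contains the elementary matrices.
\end{itemize}

Actions of infinite groups will be assembled by the following lemma.

\begin{lemma}\label{limit}
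Let $\Gamma$ be the union of finite subgroups $G_1\subset G_2\subset\cdots$, and let $\phi_j:G_j\to\Aut(W)$ be free actions on a variety $W$. Assume that for each $i$ the homomorphisms $\phi_j|_{G_i}$, $j\ge i$, fall into finitely many conjugacy classes under $\Aut(W)$. Then $\Gamma$ acts freely on $W$.
\end{lemma}

\begin{proof}
These finite nonempty sets of classes form an inverse system under restriction, so their inverse limit is nonempty. Choose an element of the limit, and representatives $\psi_i:G_i\to\Aut(W)$ of its terms. Conjugating $\psi_2,\psi_3,\dots$ in turn, we arrange that $\psi_{i+1}$ extends $\psi_i$. The union of the $\psi_i$ is a free action.
\end{proof}

\begin{lemma}\label{base}
Let $A=E^g$. There is a torsor $Y\to A$ under a vector bundle such that $Y$ is affine of dimension $5g$ and the translation action of $A_{\tors}$ on $A$ lifts to $Y$.
\end{lemma}

\begin{proof}
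Taking products, we reduce to $g=1$. The complement of the diagonal in $\BP^1\times\BP^1$ is affine, and it is a torsor under $\CO(-2)$ over $\BP^1$. Its fiber product $Q$ with the total space of $\CO(2)$ is an affine variety and a torsor under $\mathcal F=\CO(-2)\oplus\CO(2)$. There is an exact sequence
$$0\to\CO(-2)\to\CO^{2}\to\CO(2)\to0,$$
so the pullback of $\mathcal F$ to any affine scheme over $\BP^1$ is trivial. Torsors under vector bundles on affine schemes are trivial too. Hence
\begin{equation}\label{triv}
T\times_{\BP^1}Q\cong T\times\BA^2\quad\text{over $T$, for every affine scheme $T$ over $\BP^1$.}
\end{equation}

For a finite morphism $h:E\to\BP^1$, the torsor $h^*Q$ over $E$ is finite over $Q$, and hence affine. If $h'$ is another finite morphism, two applications of \eqref{triv} give isomorphisms over $E$
\begin{equation}\label{dan}
h^*Q\times\BA^2\cong h^*Q\times_E h'^*Q\cong h'^*Q\times\BA^2 .
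\end{equation}
Fix $h$ and put $Y_j=[j!]^*h^*Q\times\BA^2$, with its natural action of $E[j!]$. Take $h'=h\circ[j+1]$ in \eqref{dan} and pull back by $[j!]$. We obtain an $E[j!]$-equivariant isomorphism $Y_j\cong Y_{j+1}$ over $E$. These isomorphisms give compatible actions of all the groups $E[j!]$ on $Y=Y_1$.
\end{proof}

The next proposition is the only place where $\BA^1$-homotopy theory is used. The idea of combining Suslin's matrices with rationalization is taken from Asok, Fasel and Hopkins \cite{AFH}.

\begin{proposition}\label{unstable}
Let $X$ be a smooth affine variety, $r\ge3$, and $\gamma\in\SL_r(k[X])$. If the class of $\gamma$ in $K_1(k[X])$ is trivial, then some positive power of $\gamma$ is null-homotopic in $\SL_r(k[X])$.
\end{proposition}

\begin{proof}
The matrix $\gamma$ becomes a product of elementary matrices in some $\SL_n$. By descending induction it suffices to prove the following for $m\ge4$: a matrix in $\SL_{m-1}(k[X])$ that is null-homotopic in $\SL_m(k[X])$ has a positive power that is null-homotopic in $\SL_{m-1}(k[X])$.

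Put $S=\BA^m\setminus\{0\}$, with base point $(1,0,\dots,0)$. We write $\Map$ for mapping spaces in $\BA^1$-homotopy theory, based at the constant map. We use three known facts.
\begin{itemize}
\item[(1)] The first row map is part of an $\BA^1$-fiber sequence
$$\SL_m\to S\to B\SL_{m-1}\to B\SL_m.$$
For $n\ge3$, the group $\pi_1\Map(X,B\SL_n)=[X,\SL_n]_{\BA^1}$ is the quotient of $\SL_n(k[X])$ by the null-homotopic matrices (\cite[Chapters 8 and 9]{Mo}, \cite{AHW}).
\item[(2)] The space $S\simeq S^{m-1}\wedge\BG_m^{\wedge m}$ is $\BA^1$-simply connected. Its pointed self-maps are classified by their degree in $GW(k)=\BZ$. Raising one coordinate to the power $n$ has degree $n$ \cite[Chapter 6]{Mo}.
\item[(3)] Rationalization of an $\BA^1$-simply connected space tensors its $\BA^1$-homotopy sheaves with $\BQ$ \cite[Section 4]{AFH}. In particular, a self-map of $S$ of nonzero degree, being a nonzero multiple of the identity of a suspension, induces isomorphisms on all the sheaves $\pi_i^{\BA^1}(S)\otimes\BQ$.
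\end{itemize}
By (1) there is an exact sequence of groups
$$\pi_1\Map(X,\SL_m)\to\pi_1\Map(X,S)\to[X,\SL_{m-1}]_{\BA^1}\to[X,\SL_m]_{\BA^1}.$$
So it is enough to show that every element of $\pi_1\Map(X,S)$ has a positive power in the image of the first arrow.

By Suslin's theorem \cite{Su}, if $(u_1,\dots,u_m)$ is a unimodular row over a commutative ring, then $(u_1^{(m-1)!},u_2,\dots,u_m)$ is the first row of a matrix of determinant one. Apply this to the quadric $\sum u_iv_i=1$, which is $\BA^1$-equivalent to $S$. Multiply the resulting matrix on the left by the inverse of its value at the base point; this does not change its first row. We obtain a pointed map $\varphi:S\to S$ of degree $(m-1)!$ that factors through $\SL_m\to S$.

By (2) and (3), the homotopy fiber of $\varphi$ is connected, and its homotopy sheaves $T_i$, $i\ge1$, are torsion abelian sheaves. Since $S$ is simply connected, the Moore--Postnikov tower of $\varphi$ is a tower of principal fibrations $\cdots\to S_1\to S_0=S$ with fibers $K(T_i,i)$. It gives exact sequences of groups
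$$\pi_1\Map(X,S_i)\to\pi_1\Map(X,S_{i-1})\to H^i_{\mathrm{Nis}}(X,T_i).$$
The last group is torsion, because Nisnevich cohomology of $X$ commutes with filtered colimits, and it vanishes for $i>\dim X$. Therefore every element of $\pi_1\Map(X,S)$ has a positive power that lifts through the whole tower. This power lies in the image of $\varphi_*$, and so it comes from $\pi_1\Map(X,\SL_m)$.
\end{proof}

We need an exponent that does not depend on the variety. It is obtained from a universal example.

\begin{lemma}\label{uniform}
Fix integers $r\ge3$, $d\ge0$ and $c_1,\dots,c_s$. There is an integer $e\ge1$ with the following property. Let $U$ be a smooth affine variety of dimension $d$, and let
$$\CO_U^r=D_0\oplus D_1\oplus\dots\oplus D_s,$$
where $D_1,\dots,D_s$ are line bundles with $\sum_{j\ge1} c_j[D_j]=0$ in $K_0(U)$. Let $M$ be a line bundle that is trivial on each of two open sets covering $U$. Then the bundle
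$$D_0\oplus\bigoplus_{j=1}^s D_j\otimes M^{ec_j}$$
is trivial.
\end{lemma}

\begin{proof}
We may assume that $s\le r$ and $\sum c_j=0$, since otherwise there is no such decomposition. Given a decomposition, let $\gamma(t)$ be the matrix that acts on $D_0$ as the identity and on $D_j$ as $t^{c_j}$. It has determinant one. Put
$$D_{\pm}=\CO^{d+1}\oplus\bigoplus_{\pm c_j>0}D_j^{\oplus|c_j|}.$$
Decompositions of $\CO^r$ with the given ranks are parametrized by the smooth affine variety $\GL_r/(\GL_{r-s}\times\BG_m^s)$. Let $\mathcal U$ be the bundle of isomorphisms $D_+\to D_-$ over it. This is again a smooth affine variety, and it depends only on the fixed integers.

On $\mathcal U\times\BG_m$, the class of $\gamma(t)$ in $K_1$ equals $[D_+,t]-[D_-,t]=0$. By Proposition \ref{unstable}, there are $e\ge1$ and
$$\alpha(t,z)\in\SL_r\bigl(k[\mathcal U][t^{\pm1},z]\bigr)\quad\text{with}\quad\alpha(t,0)=1,\quad\alpha(t,1)=\gamma(t^e).$$

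Now let $U$ be as in the statement. By Bass's theorem $D_+\cong D_-$ on $U$. Thus the decomposition is induced by a morphism $U\to\mathcal U$, and we may pull $\alpha$ back to $U$. Let $f$ be a transition function of $M$ for a covering $U=U_1\cup U_2$. Glue the trivial bundles of rank $r$ on $U_1\times\BA^1$ and $U_2\times\BA^1$ by $\alpha(f,z)$. The result is trivial at $z=0$, and at $z=1$ it is the bundle in the statement. By Lindel's theorem these two restrictions are isomorphic.
\end{proof}

\section{Admissible bundles and related actions}\label{s2}

Let $g\ge1$ and $A=E^g$. We say that a line bundle on $A$ is of {\sl product type} if it is isomorphic to $\CO(n_1o)\boxtimes\dots\boxtimes\CO(n_go)$ for some integers $n_i$. Since $[m]^*\CO(o)\cong\CO(m^2o)$, such bundles are preserved by $[m]^*$.

\begin{defn}
A torsion group $H$ is of {\sl theta type} over $A$ if it is endowed with a homomorphism $\tau:H\to A_{\tors}$ with central kernel $Z$, and with an injective character $\chi:Z\to k^*$, such that the following holds. For every finite subgroup $G\subset H$, acting on $A$ by translations through $\tau$, there is a $G$-line bundle of product type on which $G\cap Z$ acts by $\chi$.
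\end{defn}

Such a group is countable and locally finite. We first reduce Theorem \ref{main} to groups of this kind.

\begin{lemma}\label{theta}
Let $\Gamma$ be a two-step torsion group with $a(\Gamma)\le a$, and put $g=a(a+1)/2$.
\begin{itemize}
\item[(i)] For every Sylow subgroup $P$ of $\Gamma$, the quotient of $P$ by its center is finite and is generated by $2g$ elements.
\item[(ii)] $\Gamma$ embeds in a product of $a$ groups of theta type over $E^g$.
\end{itemize}
\end{lemma}

\begin{proof}
A nilpotent torsion group is the direct sum of its Sylow subgroups. Let $P$ be the Sylow $p$-subgroup of $\Gamma$, let $C$ be its center, and let $B\supset C$ be a maximal abelian subgroup of $P$. The socle of $B$ has order at most $p^a$, so $B$ embeds in $(\BQ_p/\BZ_p)^a$. Hence $B=D\times F$, where $D$ is divisible and $F$ is finite with at most $a$ generators.

Commutators embed $P/B$ in $\Hom(B,C)$. A homomorphism of finite order vanishes on $D$. Therefore $D\subset C$, and $P/B$ embeds in $\Hom(F,C)$, a finite abelian group with at most $a^2$ generators. As $B/C$ is a quotient of $F$, this proves (i).

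Let $\chi_p$ be a character of $C$, and put $C'=\{x\in P\mid\chi_p([x,P])=1\}$. The group $C'/\ker\chi_p$ is central in $P/\ker\chi_p$. Thus $\chi_p$ extends to a character $\chi_p'$ of $C'$, whose kernel is normal in $P$. Put $H_p=P/\ker\chi_p'$. The center of $H_p$ is embedded in $k^*$ by $\chi'_p$, and the commutator form on $P/C'$ is nondegenerate. By (i), $P/C'$ is an orthogonal sum of $g$ hyperbolic planes $(\BZ/n_i)^2$, where the $n_i$ are powers of $p$, possibly equal to $1$.

Put $L_p=\CO(n_1o)\boxtimes\dots\boxtimes\CO(n_go)$. Its theta group is a central extension of $\prod E[n_i]$ by $k^*$ with nondegenerate commutator form \cite[Section 23]{Mu}. We identify $P/C'$ with $\prod E[n_i]$ so that the two forms agree. Since $k^*$ is divisible, a central extension of a finite abelian group by $k^*$ is determined by its commutator form. Hence $H_p$ embeds in the theta group. In other words, $H_p$ acts on $L_p$ over a homomorphism $\tau_p:H_p\to A_{\tors}$. The kernel of $\tau_p$ is the center, and it acts by $\chi_p'$.

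Make such a choice for each $p$, and put $H=\bigoplus H_p$, $\tau=\sum\tau_p$ and $\chi=\prod\chi_p'$. A finite subgroup $G\subset H$ involves only a finite set $\mathcal S$ of primes. For $p\in\mathcal S$ choose an integer $m_p$ that acts as $1$ on the finite group $\tau_p(H_p)$, and as $0$ on $\tau_q(H_q)$ for the other $q\in\mathcal S$. The map $[m_p]:A\to A$ is equivariant with respect to the projection $G\to H_p$. Hence $\bigotimes_{p\in\mathcal S}[m_p]^*L_p$ is a $G$-line bundle of product type, and $G\cap\ker\tau$ acts on it by $\chi$. So $H$ is of theta type.

Finally, each center $C$ has $a$ characters whose kernels intersect trivially. They give $a$ quotients of $\Gamma$ of theta type. The homomorphism from $\Gamma$ to their product is injective on the center. As $\Gamma$ is nilpotent, it is injective.
\end{proof}

For the rest of the section, $H$ is a group of theta type over $A$, and $G\subset H$ is a finite subgroup. We use the following notation.

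\begin{description}
\item[a] $Y$ is the affine variety of Lemma \ref{base}, and $H$ acts on it through $\tau$. The group $\tau(G)$ acts freely, so $Y/G$ is smooth and affine of dimension $5g$.

\item[b] Let $x_i\in K_0(A)=K_0(Y)$ be the pullback of $[\CO(o)]-1$ from the $i$-th factor. Then $x_i^2=0$. For $I\subset\{1,\dots,g\}$ put $x_I=\prod_{i\in I}x_i$. The $x_I$ are linearly independent over $\BQ$. Indeed, the Euler characteristic of $x_Ix_J$ on $A$ is $1$ if $I$ and $J$ are complementary, and $0$ otherwise.

\item[c] A {\sl weight} is a character of the cyclic group $G\cap Z$. Every weight $w$ is a power of $\chi$, so there is a $G$-line bundle $L_w$ of product type and of weight $w$. We fix one, and use the same letters for bundles on $A$ and for their pullbacks to $Y$.

\item[d] Every $G$-bundle $V$ on $Y$ is the direct sum of its weight components $V_w$, and $V_w\otimes L_w^{-1}$ descends to $Y/G$. Thus the theorems of Serre and Bass apply equivariantly to components of rank $>5g$. The group $K_0^G(Y)$ is graded by weights.

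\item[e] Fix $N\ge1$ with $N\tau(G)=0$. Let $M_i$ be the pullback of $\CO(o)$ under the $G$-invariant morphism $[N]\circ\mathrm{pr}_i:A\to E$. It is a $G$-line bundle of product type and of trivial weight. Put $M_I=\bigotimes_{i\in I}M_i$ and $y_i=[M_i]-1\in K_0^G(Y)$. Then $y_i^2=0$, and the forgetful homomorphism
$$\Phi:K_0^G(Y)\to K_0(Y)$$
takes $y_i$ to $N^2x_i$.

\item[f] $\Lambda\subset K_0^G(Y)$ is the subring spanned by the pullbacks of all $G$-line bundles of product type on $A$.

\item[g] By the Hilbert--Waring theorem, there are integers $s_j$ such that every nonnegative integer is a sum of $s_j$ $j$-th powers of nonnegative integers. Put
$$\sigma=\prod_{j=1}^g(s_j+1),\qquad \rho=2^g+5g,\qquad r=\rho(\sigma+1),\qquad d=5g+r^2.$$
These numbers depend only on $g$.
\end{description}

\begin{defn}\label{adm}
A $G$-bundle $V$ of rank $r$ on $Y$ is {\sl admissible} if
\begin{itemize}
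\item[(1)] $[V]\in\Lambda$ and $\Phi[V]=r$;
\item[(2)] every nonzero weight component of $V$ has rank at least $\rho$;
\item[(3)] $G\cap Z$ acts faithfully on $V$.
\end{itemize}
\end{defn}

\begin{remark}\label{admrem}
An admissible bundle stays admissible on restriction to a subgroup of $G$. By Bass's theorem, it is determined as a $G$-bundle by its class in $K_0^G(Y)$, and it is trivial as a vector bundle.

Let $\Fr(V)\to Y$ be its frame bundle. It is a smooth affine variety of dimension $d$, and $G$ acts on it freely. Indeed, elements outside $Z$ have no fixed points on $Y$, while nontrivial elements of $G\cap Z$ fix no frame by (3). We put
$$W(V)=\Fr(V)\times\GL_r,$$
with $G$ acting trivially on the second factor. As a variety, $W(V)\cong Y\times\GL_r\times\GL_r$.
\end{remark}

\begin{lemma}\label{exist}
There exists an admissible $G$-bundle.
\end{lemma}

\begin{proof}
For $1\le j\le g$, write $N^{2g}-1$ as a sum of $s_j$ $j$-th powers. We get a list of $s_j+1$ integers, one of them equal to $1$, whose $j$-th powers add up to $N^{2g}$. Let $b_1,\dots,b_\sigma$ be all the products formed by taking one entry from each of these $g$ lists. One of the $b_l$ equals $1$. The power sum $p_j=\sum_l b_l^j$ is the product of the $j$-th power sums of the lists, so $N^{2g}$ divides $p_j$ for $1\le j\le g$.

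Let $L$ be a $G$-line bundle of product type and of weight $\chi$, with degrees $n_1,\dots,n_g$. Put $n_I=\prod_{i\in I}n_i$ and $V_1=\bigoplus_l(L^{b_l})^{\oplus\rho}$. Since $\Phi[L^b]=\prod(1+bn_ix_i)$, we have
$$\Phi[V_1]=\rho\sigma+\rho\sum_{I\ne\emptyset}p_{|I|}\,n_I\,x_I .$$
The element
$$\xi=\rho-\rho\sum_{I\neq\emptyset}\frac{p_{|I|}\,n_I}{N^{2|I|}}\prod_{i\in I}y_i$$
has integer coefficients. It lies in $\Lambda$, and it has trivial weight and rank $\rho>5g$. By Serre's theorem on $Y/G$, it is the class of a $G$-bundle $V_2$ of trivial weight. Then $\Phi[V_1\oplus V_2]=r$, and $V_1\oplus V_2$ is admissible.
\end{proof}

Next we describe the differences between admissible bundles. Fix a nonempty set $\Sigma$ of weights. Let $\Lambda_\Sigma$ be the sum of the corresponding weight components of $\Lambda$, and put $\Theta=\Lambda_\Sigma\cap\ker\Phi$. Let $\Delta\subset\Theta$ be the subgroup of elements all of whose weight components have rank zero.

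\begin{lemma}\label{lattice}
The group $\Delta$ is finitely generated. There are $\theta_1,\dots,\theta_q\in\Theta$ with the following properties.
\begin{itemize}
\item[(i)] Each $\theta_l$ is an integer combination of the classes $[L_w\otimes M_I]$, $w\in\Sigma$.
\item[(ii)] The elements $y_i\theta_l$ generate a subgroup of finite index in $\Delta$.
\item[(iii)] For every admissible $V$, each $\theta_l$ maps to zero in the group $K_0^G(\Fr(V))=K_0(\Fr(V)/G)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $R=\BZ[y_1,\dots,y_g]/(y_1^2,\dots,y_g^2)$ and $\mathfrak m=(y_1,\dots,y_g)$. Two linearizations of a line bundle on $A$ differ by a character of $G$. Hence the $M_i$ generate a subgroup of finite index in the group of $G$-line bundles of product type. It follows that $\Lambda$ is finitely generated over $R$, and so over $\BZ$. In particular, $\Delta$ is finitely generated.

A subscript $\BQ$ will denote tensor product with $\BQ$. If $L$ is a $G$-line bundle of product type and of trivial weight, then $L^m$ is a product of powers of the $M_i$ for some $m\ge1$. In $K_0(Y/G)_\BQ$ we have $[L]=\exp(\frac1m\log[L^m])$, where both series are finite. So $[L]$ is a polynomial in the $y_i$. Thus the weight $w$ component of $\Lambda_\BQ$ equals $R_\BQ[L_w]$.

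The class $\Phi[L_w]$ is a unit of the algebra spanned by the $x_I$. By {\bf b} and {\bf e}, this algebra is a free $R_\BQ$-module of rank one. Hence $\Phi$ maps $(\Lambda_\Sigma)_\BQ$ onto a free $R_\BQ$-module, and its kernel $\Theta_\BQ$ is a direct summand. Therefore
$$\Delta_\BQ=\Theta_\BQ\cap\mathfrak m(\Lambda_\Sigma)_\BQ=\mathfrak m\,\Theta_\BQ=\sum_i y_i\Theta_\BQ .$$
The classes $[L_w\otimes M_I]$ span $(\Lambda_\Sigma)_\BQ$. So we can choose finitely many $\theta_l\in\Theta$ that span $\Theta_\BQ$ over $\BQ$ and satisfy (i). They satisfy (ii) as well.

Let $V$ be admissible, let $\pi:\Fr(V)\to U=\Fr(V)/G$ be the quotient map, and let $\bar\theta_l\in K_0(U)$ be the image of $\theta_l$. Then $\pi^*\bar\theta_l=0$, since $\Phi(\theta_l)=0$. Write $[\pi_*\CO]=|G|-\nu$, with $\nu$ of rank zero. The projection formula gives $|G|\bar\theta_l=\nu\bar\theta_l$, and hence $|G|^{d+1}\bar\theta_l=0$. Replacing each $\theta_l$ by $|G|^{d+1}\theta_l$, we obtain (iii) and keep (i) and (ii).
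\end{proof}

\begin{lemma}\label{move}
Let $\theta$ be one of the $\theta_l$. There is $e\ge1$ with the following property. For every admissible $V$ whose set of weights is $\Sigma$, every $i$ and every $\varepsilon=\pm1$, there is an admissible $V'$ with the same set of weights such that
$$[V']=[V]+\varepsilon e\,y_i\theta$$
and the $G$-varieties $W(V)$ and $W(V')$ are isomorphic.
\end{lemma}

\begin{proof}
Write $\theta=\sum_{j=1}^sc_j[D_j]$, where the $D_j$ are distinct bundles of the form $L_w\otimes M_I$ with $w\in\Sigma$. Let $e$ be the integer that Lemma \ref{uniform} attaches to $r,d,c_1,\dots,c_s$. It does not depend on $V$.

At most $2^g$ of the $D_j$ have a given weight, and each $V_w$, $w\in\Sigma$, has rank at least $2^g+5g$. Repeated use of Serre's theorem gives a decomposition of $G$-bundles $V=D_0\oplus D_1\oplus\dots\oplus D_s$. Put
$$V'=D_0\oplus\bigoplus_{j=1}^sD_j\otimes M_i^{\varepsilon ec_j}.$$
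Since $[M_i^n]=1+ny_i$, the class of $V'$ is as stated. The weight components of $V$ and $V'$ have equal ranks, and $\Phi(y_i\theta)=0$. So $V'$ is admissible.

Pull all these bundles back to $\Fr(V)$ and descend them to $U=\Fr(V)/G$. The tautological frame is $G$-invariant, so $V$ becomes $\CO_U^r$. By Lemma \ref{lattice}(iii), $\sum c_j[D_j]=0$ in $K_0(U)$. The bundle $M_i^{\varepsilon}$ becomes the pullback of $\CO(\varepsilon o)$ under a morphism $U\to E$. It is therefore trivial on two open sets covering $U$, namely the preimages of $E\setminus\{o\}$ and of a suitable neighborhood of $o$. By Lemma \ref{uniform}, $V'$ becomes trivial on $U$. This means that there is a $G$-equivariant isomorphism
\begin{equation}\label{fp}
\Fr(V)\times_Y\Fr(V')\cong\Fr(V)\times\GL_r=W(V).
\end{equation}

Now repeat the construction for $V'$ and $-\varepsilon$, starting from a new splitting of $V'$ with the original summands $D_1,\dots,D_s$. It produces an admissible bundle with class $[V]$. By Remark \ref{admrem} this bundle is isomorphic to $V$. Hence the left side of \eqref{fp} is also equivariantly isomorphic to $W(V')$.
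\end{proof}

\begin{proposition}\label{finite}
As $V$ runs over all admissible $G$-bundles, the $G$-varieties $W(V)$ fall into finitely many isomorphism classes.
\end{proposition}

\begin{proof}
There are finitely many possibilities for the ranks of the weight components of $V$. Fix these ranks, and let $\Sigma$ be the set of weights that occur. The classes of the admissible bundles with these ranks lie in one coset of $\Delta$.

Let $e_l$ be the integer attached to $\theta_l$ by Lemma \ref{move}. By Lemma \ref{lattice}, the elements $e_ly_i\theta_l$ generate a subgroup $\Delta'$ of finite index in $\Delta$. Suppose that $V,V'$ are two of our bundles with $[V']-[V]\in\Delta'$. Finitely many applications of Lemma \ref{move} give an admissible $V''$ with $[V'']=[V']$ and $W(V'')\cong W(V)$. By Remark \ref{admrem}, $V''\cong V'$. So the given ranks account for at most $[\Delta:\Delta']$ isomorphism classes.
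\end{proof}

\section{Proof of Theorem \ref{main}}\label{s3}

We now prove Theorem \ref{main}, and then the other statements of the Introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $g=a(a+1)/2$, take $Y$ and $r$ as in Section \ref{s2}, and put
$$W=Y\times\GL_r\times\GL_r,\qquad W_a=W^a.$$
The variety $W_a$ is smooth and affine, and it is birational to the product of $E^{ga}$ and a projective space.

Let $H$ be a group of theta type over $E^g$. Write it as a union of finite subgroups $G_1\subset G_2\subset\cdots$. By Lemma \ref{exist} there is an admissible $G_j$-bundle $V_j$ for each $j$. An isomorphism of varieties $W(V_j)\cong W$ gives a free action of $G_j$ on $W$. For fixed $i$, all the $V_j$ with $j\ge i$ are admissible $G_i$-bundles. By Proposition \ref{finite}, the resulting actions of $G_i$ fall into finitely many conjugacy classes. By Lemma \ref{limit}, $H$ acts freely on $W$.

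Consequently a product of $a$ groups of theta type over $E^g$ acts freely on $W_a$. By Lemma \ref{theta}, $\Gamma$ is a subgroup of such a product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class} and Corollary \ref{bir}]
Clearly (i) implies (ii). By Bass and Lubotzky \cite{BL}, a finitely generated subgroup of $\Aut(X)$ has a torsion-free subgroup of finite index. So a torsion subgroup of $\Aut(X)$ is locally finite, and (ii) implies (iii).

Assume (iii). The group $\Bir(X)$ is quasi-bounded. For non-uniruled varieties this is \cite[Remark 6.9]{PS}, and for rationally connected varieties of dimension $n$ one has $a(\Bir(X))\le 2n$ by \cite{KZ}. The general case follows from the maximal rationally connected fibration, since quasi-boundedness is preserved by extensions.

By Guld's theorem \cite{Gu}, there is $J=J(X)$ such that every finite subgroup $G\subset\Bir(X)$ has a two-step subgroup of index at most $J$. For finite $G\subset\Gamma$, let $\mathcal N(G)$ be the finite nonempty set of all such subgroups. Intersection makes the sets $\mathcal N(G)$ into an inverse system. Its index set is directed, because $\Gamma$ is locally finite. So the inverse limit is nonempty. The union of the members of a compatible family is a two-step subgroup of $\Gamma$ of index at most $J$. This proves (iv), with bounds that depend only on $X$.

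Assume (iv). Let $a(\Gamma)\le a$, and let $\Gamma_0\subset\Gamma$ be a two-step subgroup of index at most $J$. The action on cosets embeds $\Gamma$ in the wreath product $\Gamma_0^J\rtimes\mathfrak S_J$. Fix a free action of $\Gamma_0$ on $W_a$. The wreath product acts naturally on $W_a^J$, and it acts on $\GL_J$ through left multiplication by permutation matrices. The diagonal action on $W_a^J\times\GL_J$ is free. This proves (i). The last variety depends only on $a$ and $J$, which also proves Corollary \ref{bir}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heis}]
The group $\bigoplus_p\mathcal H_p$ is a two-step torsion group whose finite abelian subgroups have two generators. So it acts freely on $W_2$. Every abelian subgroup of $\mathcal H_p$ has index at least $p$, which gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bundles}]
Each $\mathcal H_p$ is of theta type over $E$, as in the proof of Lemma \ref{theta}. By Lemma \ref{exist} with $g=1$, it acts faithfully on the total space $Y\times\BA^r$ of an admissible bundle. This variety is an affine space bundle over $E$ and does not depend on $p$. So its automorphism group is not Jordan.

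Now let $W\to A$ be any $\BA^n$-bundle as in the statement, and let $\Gamma\subset\Aut(W)$ be a torsion group. Morphisms $\BA^n\to A$ are constant, so $\Gamma$ acts on $A$. Torsion subgroups of $\GL_m(\BZ)$ are finite. By Theorem \ref{class}, after passing to a subgroup of finite index we may assume that $\Gamma$ is two-step and quasi-bounded, and that it acts on $A$ by translations through some $\tau:\Gamma\to A_{\tors}$. Let $P_p$ be its Sylow subgroups. By Lemma \ref{theta}(i), it suffices to prove that $P_p$ is abelian for all but finitely many $p$.

We use the classical topology. The closures of the groups $\sum_{p\ge m}\tau(P_p)$ stabilize, as $m$ grows, to a closed subgroup $B\subset A$. It is connected, because $\tau(P_p)$ lies in its identity component for large $p$. Take $p>n$ with $\tau(P_p)\subset B$, and suppose that $[P_p,P_p]$ contains an element $z$ of order $p$.

The element $z$ is central in $\Gamma$ and acts trivially on $A$. Its fixed locus $F$ is $\Gamma$-stable and smooth over $A$. By Smith theory, the fibers of $F\to A$ are nonempty and $\BF_p$-acyclic. So $F$ is connected. The Leray spectral sequence with compact supports and Poincar\'e duality show that $F\to A$ induces an isomorphism on homology with coefficients in $\BF_p$. The integral homology groups are finitely generated. Hence the same holds with coefficients in $\BZ_{(q)}$, for $q=p$ and for almost all primes $q$. For such $q$ and any finite $G\subset\Gamma$ we obtain
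$$H^2_G(F,\BZ_{(q)})=H^2_G(A,\BZ_{(q)})=H^2(\pi_G,\BZ_{(q)}),$$
where $\pi_G=\{(x,v)\in G\times\Lie A\mid\tau(x)=\exp v\}$.

Let $L$ be the determinant of a nonzero eigenbundle of $z$ in the normal bundle of $F$. It is $\Gamma$-equivariant, and $z$ acts on it nontrivially because $p>n$. Its Chern class is a rational alternating form $c$ on $\Pi=H_1(A,\BZ)\subset\Lie A$.

Let $q$ be as above, let $x\in P_q$, and write $\tau(x)=\exp v$ with $v\in\Pi[1/q]$. The equivariant Chern class of $L$ extends $c$ to an alternating $\BZ_{(q)}$-valued form on the abelian group $\pi_{\langle x\rangle}$. Thus $c(v,\Pi)\subset\BZ_{(q)}$. For almost all $q$, the form $c$ is unimodular over $\BZ_{(q)}$ modulo its radical, and then $\tau(x)$ lies in the subtorus $\exp(\ker c)$. It follows that $B\subset\exp(\ker c)$.

Choose a finite subgroup $G\subset P_p$ with $z\in[G,G]$. Let $\pi'\subset\pi_G$ be the subgroup defined by $v\in\Lie B$. It surjects onto $G$, with kernel $H_1(B,\BZ)$. Since $c$ vanishes on this kernel, the restriction of $c_1^G(L)$ to $\pi'$ is a torsion element of $H^2(\pi',\BZ_{(p)})$. It therefore comes from a homomorphism $\pi'\to\BQ/\BZ_{(p)}$. But $(z,0)$ lies in the commutator subgroup of $\pi'$, so $c_1^G(L)$ restricts to zero on $\langle(z,0)\rangle$. This means that $z$ acts trivially on $L$, a contradiction.
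\end{proof}

\end{document}
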